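\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Large deviations for Dean--Kawasaki type equations]
{Large deviations for Dean--Kawasaki type equations\\ up to the critical correlation length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider conservative SPDEs with square-root noise of intensity $\e$ and correlation
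length $\delta$ in dimension $d\ge1$. For the Dean--Kawasaki, porous medium and exclusion
equations, we prove the large deviation principle of macroscopic fluctuation theory whenever
$\e\delta^{-d}\to0$. It was known when $\e\delta^{-d-2}\to0$. For the Dean--Kawasaki and
exclusion equations the new condition is also necessary. For equations of exclusion type we
further treat the critical scale $\e\asymp\delta^d$, where a large deviation principle holds
with an averaged diffusivity and an averaged mobility.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the small-noise large deviation principle (LDP) for the following equation
on the torus $\TT=\RR^d/\mathbb Z^d$:
\begin{equation}\label{eq}
\partial_t\rho^\e=\Delta\Phi(\rho^\e)-\sqrt\e\,\nabla\cdot\big(\sigma(\rho^\e)\circ(\eta_\e*\dot W)\big).
\end{equation}
Here $\dot W$ is an $\RR^d$-valued space-time white noise, $\circ$ is the Stratonovich product,
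and the kernel $\eta_\e$ smooths the noise on a length scale $\delta=\delta(\e)\to0$. The main
examples are the Dean--Kawasaki equation ($\Phi(r)=r$, $\sigma(r)=\sqrt r$), its porous medium
version ($\Phi(r)=r^m$, $\sigma(r)=r^{m/2}$), and the exclusion equation ($\Phi(r)=r$,
$\sigma(r)=\sqrt{r(1-r)}$).

\smallskip
Such equations are the continuum models of fluctuating hydrodynamics for systems of about $1/\e$
particles; see Dean \cite{De}, Kawasaki \cite{Ka} and Giacomin, Lebowitz and Presutti \cite{GLP}.
Their small-noise asymptotics should give the action of macroscopic fluctuation theory \cite{MFT},
which governs the exclusion and zero range processes \cite{KOV,BKL}. A correlation cell contains
about $\delta^d/\e$ particles. The model is therefore expected to be accurate as soon as
$\e\delta^{-d}$ is small, while taking $\delta$ to be the lattice spacing gives $\e\asymp\delta^d$.

\smallskip
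Fehrman and Gess \cite{FG24} proved that \eqref{eq} is well posed. They established the LDP for
the Dean--Kawasaki and porous medium equations in \cite{FG23}, and Dirr, Fehrman and Gess
\cite{DFG} did so for the exclusion equation. Both theorems assume
\begin{equation}\label{old}
\e\delta^{-d-2}\to0,
\end{equation}
with $1/\delta$ a Fourier cut-off. This condition makes the entropy produced by the noise
negligible. Mariani \cite{Ma} had earlier considered smooth $\sigma$. Later extensions include
\cite{FGR,JSW,Ji}; the most recent of these still assumes \eqref{old}, and we know of no LDP for
\eqref{eq} beyond that range. Typical fluctuations of discretized or regularized It\^o versions
have been analysed by Cornalba and Fischer \cite{CF} and by Djurdjevac, Kremp and Perkowski
\cite{DKP}. For the Allen--Cahn equation with additive noise, Hairer and Weber \cite{HW} showed
that the relative size of $\e$ and $\delta$ can change the rate function.

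\smallskip
We determine the exact range in which \eqref{eq} has the expected large deviations.
Theorem \ref{main1} replaces \eqref{old} by $\e\delta^{-d}\to0$ for all three examples, in every
dimension. Theorem \ref{main3} shows that this cannot be weakened for the Dean--Kawasaki and
exclusion equations. Theorem \ref{main2} describes the critical scale for equations of exclusion
type: the LDP persists, but its coefficients are averaged over the microscopic fluctuations.

\smallskip
The strategy is taken from the work of Sun, Wang, Xu and Yang \cite{SWXY} on a slow-fast Burgers
system. They use the variational representation of \cite{BD} and observe that a control of bounded
energy is too weak to disturb a sufficiently fast variable. The controlled system can then be
compared with two auxiliary processes: a slow one that keeps the control and drops the noise, and
a fast one that keeps the noise and drops the control. Equation \eqref{eq} has no explicit fast
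variable, but its oscillations at scale $\delta$ act as one. At the critical scale, a control of
bounded energy spreads a relative entropy of order $\delta^{-d}$ over $\delta^{-d-2}$ microscopic
space-time cells, so it should be invisible in a typical cell. Our slow auxiliary process is
\eqref{aux}. Our fast one is the uncontrolled solution started from a constant density, and
restarting it plays the role of Khasminskii's time discretization \cite{Kh}.

\smallskip
The difficulty is to find a distance in which to make these comparisons. The noise is harmless in
$H^{-1}$, a classical setting for nonlinear diffusions \cite{Br,KR} that is also used in
\cite{DKP}. But $L^2$ controls are critical for $L^1$ (see \cite{FG23}). We use the Moreau envelope
of the $L^1$ norm with respect to the $H^{-1}$ metric, which is the value of a double obstacle
problem. The control produces an error of order one in each envelope. The errors at different
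dyadic scales are almost orthogonal, so they become small after averaging over many scales.
A one-sided version of the same functional controls the logarithmic It\^o correction. For a fixed
noise, estimates on $\log\rho$ were obtained by Fehrman \cite{Fe}; we need uniform integrability,
uniformly in the correlation length and in the control. Two further ideas are borrowed. Proving
local equilibrium by ordering a solution against a family of homogeneous ones is modelled on
Rezakhanlou's treatment of attractive particle systems \cite{Re}. Deriving relaxation from variance
bounds is familiar from stochastic homogenization \cite{GO}.

\smallskip
Section 2 contains the assumptions, the main results and the outline of their proofs. Section 3
develops the obstacle estimates. Section 4 studies the frozen equation and the skeleton equations,
and Section 5 identifies the limits of the controlled processes. The Appendix gives the weak
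convergence criterion in the form we use. Constants $C$ may vary between occurrences and never
depend on $\e$ or on the regularization parameter $n$; subscripts display some of their dependences.

\section{Notations and main results}

Fix $T>0$ and put $Q=(0,T)\times\TT$. We write $\|\cdot\|_r$ for the norm of $L^r(\TT)$,
$\la\cdot,\cdot\ra$ for the inner product of $L^2(\TT)$, $r'$ for the conjugate exponent of $r$,
and $|O|$ for the measure of a set $O$. For $w$ of mean zero let
$\|w\|_{-1}=\|\nabla\Delta^{-1}w\|_2$. By Plancherel's theorem,
\begin{equation}\label{planch}
\sum_{i=1}^d\|\partial_if\|_{-1}^2\le\|f\|_2^2 .
\end{equation}
Let $W$ be a cylindrical Wiener process on $L^2(\TT;\RR^d)$, and let $\cA_N$ be the set of
predictable controls $g$ with $\|g\|^2_{L^2(Q)}\le N$ a.s. The first two conditions below are
always in force.

\medskip\noindent\textbf{(A1)} The state interval $J$ and the coefficients are of one of two types.
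\begin{itemize}
\item[(Z)] $J=[0,\infty)$, $\Phi(r)=r^m$ and $\sigma(r)=r^{m/2}$ with $m\ge1$. We put $q=m+1$.
\item[(E)] $J=[0,1]$, $\Phi\in C^\infty([0,1])$, $\Phi(0)=0$ and $\Phi'\ge c_0>0$. The function
$\sigma\in C([0,1])$ vanishes at $0$ and $1$, is smooth and positive on $(0,1)$, and satisfies
$\sigma'(r)^2\le C/(r(1-r))$. We put $q=2$.
\end{itemize}

\noindent\textbf{(A2)} The kernels $\eta_\e\in C^\infty(\TT)$ are real and even,
$|\hat\eta_\e|\le1$, and $\hat\eta_\e(k)\to1$ for each $k$. We put
\[
\kappa=\kappa_\e=\e\|\eta_\e\|_2^2 .
\]
For a mollifier of width $\delta$, or a Fourier cut-off at $1/\delta$, one has
$\kappa\asymp\e\delta^{-d}$. The two regimes are as follows.

\medskip\noindent\textbf{(A3)} $\kappa_\e\to0$. Each initial datum $\rho_0^\e$ is bounded and
$J$-valued, $\sup_\e\int\rho_0^\e\log\rho_0^\e<\infty$, and $\rho^\e_0\to\rho_0$ weakly in $L^1$.

\medskip\noindent\textbf{(A4)} Type (E) holds and $\kappa_\e\to a\in(0,\infty)$. The kernel is
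$\eta_\e=\delta^{-d}\eta(\cdot/\delta)$, where $\eta$ is a smooth even probability density supported
in the unit ball. The initial datum $\rho_0$ is fixed and takes values in a compact subset of $(0,1)$.

\medskip
For both types in (A1),
\begin{equation}\label{struct}
|r-s|^q+|\sigma(r)-\sigma(s)|^{2q'}\le C(\Phi(r)-\Phi(s))(r-s),\qquad r,s\in J.
\end{equation}
For (E) this holds because $\sigma$ is $\frac12$-H\"older. For (Z) and $r>s$, use
$\sigma(r)-\sigma(s)\le C(r-s)r^{m/2-1}$, $\Phi(r)-\Phi(s)\ge(r-s)r^{m-1}$ and $r-s\le r$.

Solutions of \eqref{eq} are constructed by regularization. Choose $\Theta_n$ with $\Theta_n(0)=0$,
$\Theta_n'\in C_c^\infty((0,\infty);[0,1])$ and $\Theta_n'=1$ on $[1/n,n]$. Set
\[
\sigma_n=\Theta_n\circ\sigma,\qquad \psi_n(r)=\int_{1/2}^r\sigma_n'(s)^2ds,\qquad
\psi(r)=\int_{1/2}^r\sigma'(s)^2ds .
\]
Then $|\sigma_n(r)-\sigma_n(s)|\le|\sigma(r)-\sigma(s)|$, $|\psi_n|\le|\psi|$, and
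$\sigma_n\to\sigma$ locally uniformly. On any compact subset of the interior of $J$, $\psi_n=\psi$
for large $n$. At a finite endpoint of $J$, $\psi$ diverges at most logarithmically. By the
Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
(\sigma_n(r)-\sigma_n(s))^2\le(\psi_n(r)-\psi_n(s))(r-s),
\end{equation}
and likewise for $\sigma,\psi$. For small $\gamma>0$, let $c_\gamma$ be the projection onto
$[\gamma,1-\gamma]$ for type (E) and onto $[\gamma,1/\gamma]$ for type (Z), and put
$\psi^\gamma=\psi\circ c_\gamma$.

Let $\Phi_n(r)=\Phi(r)+r/n$ for type (Z), $\Phi_n=\Phi$ for type (E), and
$\Psi_\e=\Phi_n+\frac\kappa2\psi_n$. The regularized equation, in It\^o form and with a control
$g\in\cA_N$, is
\begin{equation}\label{ctrl}
d\rho=\big[\Delta\Psi_\e(\rho)-\nabla\cdot(\sigma_n(\rho)\,\eta_\e*g)\big]dt
-\sqrt\e\,\nabla\cdot(\sigma_n(\rho)\,\eta_\e*dW).
\end{equation}
We can write $\sqrt\e\,\eta_\e*W=\sqrt\kappa\sum_ke_kB^k$, where the $B^k$ are independent
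$d$-dimensional Brownian motions and $\sum_ke_k^2\equiv1$. We use two known facts about the case
$g=0$ with bounded initial data; see \cite[Sections 4 and 5]{FG24} and \cite[Section 2]{DFG}.
\begin{itemize}
\item[(K1)] Equation \eqref{ctrl} has a unique probabilistically strong solution. It is $J$-valued,
conserves mass, and lies in $L^2(0,T;H^1)\cap L^q(Q)$. The $L^1$ distance of two solutions is a.s.\
bounded by its initial value.
\item[(K2)] For type (Z) and for the exclusion equation, with $\e$ fixed, these solutions converge in
probability in $L^1(Q)$ as $n\to\infty$ to the unique stochastic kinetic solution of \eqref{eq}.
\end{itemize}
By Girsanov's theorem, the solution $\rho^{\e,g}$ of \eqref{ctrl} is obtained by replacing $W$ with
$W+\e^{-1/2}\int_0^\cdot g$. As $\sigma_n$ is bounded, It\^o's formula for the $H^{-1}$ norm
\cite{KR} shows that $\rho^{\e,g}\in L^q(\Omega\times Q)$.

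In the theorems, $\rho^\e$ may denote either the kinetic solution in (K2), or the solution of
\eqref{ctrl} with $g=0$ and an arbitrary $n=n(\e)\to\infty$. All LDPs have speed $1/\e$ and a rate
function with compact level sets.

Under (A3) the skeleton equation is
\begin{equation}\label{sk0}
\partial_tz=\Delta\Phi(z)-\nabla\cdot(\sigma(z)g),\qquad z_0=\rho_0 .
\end{equation}
A solution is a $J$-valued distributional solution $z\in L^\infty(0,T;L^1)$, with
$z^{m/2}\in L^2(0,T;H^1)$ for type (Z). For type (Z), $\rho_0$ of finite entropy and $g\in L^2(Q)$,
there is exactly one solution \cite{FG23}.

\begin{theorem}\label{main1}
Under \textup{(A1)--(A3)}, $\{\rho^\e\}$ satisfies the LDP in $L^1(Q)$ with rate function
\[
I_0(z)=\inf\big\{\tfrac12\|g\|_{L^2(Q)}^2:\ z\text{ solves \eqref{sk0}}\big\}.
\]
\end{theorem}

Under (A4), let $u^{\e,\theta}$ solve \eqref{ctrl} with $g=0$, $n=n(\e)\to\infty$ and constant
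initial datum $\theta\in(0,1)$. We call this the \emph{frozen equation}. For $F\in C([0,1])$ define
\begin{equation}\label{coef}
\begin{gathered}
\bar F(\theta)=\lim_{\e\to0}\frac1T\,\EE\int_QF(u^{\e,\theta}),\qquad
\chi(\theta)=\lim_{\e\to0}\frac1T\,\EE\int_Q\big(\eta_\e*\sigma(u^{\e,\theta})\big)^2,\\
\bar\psi=\lim_{\gamma\to0}\overline{\psi^\gamma},\qquad \bar\Psi=\bar\Phi+\frac a2\bar\psi .
\end{gathered}
\end{equation}
Section 4 shows that these limits exist, extend to $\theta\in[0,1]$, and depend on $\delta(\e)$ and
$n(\e)$ only through $a$. The averaged skeleton equation is
\begin{equation}\label{ska}
\partial_tz=\Delta\bar\Psi(z)-\nabla\cdot\big(\sqrt{\chi(z)}\,g\big),\qquad z_0=\rho_0 .
\end{equation}
A solution is a $[0,1]$-valued distributional solution $z\in C([0,T];H^{-1})$ with
$\bar\Psi(z)\in L^1(Q)$.

\begin{theorem}\label{main2}
Under \textup{(A1), (A2)} and \textup{(A4)}, $\{\rho^\e\}$ satisfies the LDP in $C([0,T];H^{-1})$
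with rate function
\[
I_a(z)=\inf\big\{\tfrac12\|g\|_{L^2(Q)}^2:\ z\text{ solves \eqref{ska}}\big\}.
\]
In particular, $\rho^\e$ converges in probability to the unique solution of
$\partial_tz=\Delta\bar\Psi(z)$, $z_0=\rho_0$.
\end{theorem}

\begin{theorem}\label{main3}
Consider the Dean--Kawasaki or the exclusion equation under \textup{(A2)}. Fix a non-constant initial
datum $\rho_0$ with values in a compact subset of the interior of $J$.
\begin{itemize}
\item[(i)] The LDP in $L^1(Q)$ with rate function $I_0$ holds if and only if $\kappa_\e\to0$.
\item[(ii)] For the exclusion equation under \textup{(A4)}, the limit of $\rho^\e$ in
$C([0,T];H^{-1})$ is not $e^{t\Delta}\rho_0$.
\end{itemize}
\end{theorem}

\begin{remark}
Kinetic solutions satisfy a pathwise $L^1$ contraction \cite{FG24}, so by truncation Theorem
\ref{main1} also covers unbounded data of finite entropy. We do not obtain a critical LDP for type
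(Z) or for a sharp Fourier cut-off.
\end{remark}

\noindent\textbf{Proof of Theorems \ref{main1}--\ref{main3}.}
If $\rho^\e$ is the kinetic solution, (K2) lets us choose $n(\e)\ge1/\e$ such that the regularized
solution is within distance $\e$ of $\rho^\e$ outside an event of probability $e^{-1/\e^2}$. Under
(A4) this distance can be that of $C([0,T];H^{-1})$, by Lemma \ref{tight}. The two families are then
exponentially equivalent. It is therefore enough to treat \eqref{ctrl} with $n=n(\e)\to\infty$, and
we do so from now on.

We apply Theorem \ref{crit}. Under (A3), let $g^\e\in\cA_N$ converge in law to $g$ for the weak
topology of $L^2(Q)$. Propositions \ref{skel} and \ref{sub} show that $(\rho^{\e,g^\e},g^\e)$
converges in law to $(z,g)$, where $z$ solves \eqref{sk0}. Weak compactness of balls and weak lower
semicontinuity of the norm give condition (a), and deterministic controls give condition (b).
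Under (A4), conditions (a) and (b) are Propositions \ref{upper} and \ref{lower}, and uniqueness is
Lemma \ref{uniq}. Theorem \ref{main3} is proved in Section \ref{sharp}. \qed

\section{Some a priori estimates}

\subsection{The obstacle functionals}
For $w\in L^2(\TT)$ and $\lambda>0$ define
\[
S_\lambda(w)=\max_{h\in H^1,\ |h|\le1}\Big\{\la w,h\ra-\frac\lambda2\|\nabla h\|_2^2\Big\},\qquad
S^+(w)=\max_{h\in H^1,\ h\le1}\Big\{\la w,h\ra-\frac12\|\nabla h\|_2^2\Big\}.
\]
We use $S^+$ only when $\int w>0$, so that the maximum is attained. The letter $S$ stands for either
functional, with $\lambda=1$ in the second case. Let $h$ be a maximizer. Its gradient is unique.

By the classical regularity theory for obstacle problems \cite[Chapter IV]{KS}, $h\in H^2$, and
$v=w+\lambda\Delta h$ is nonnegative on $\{h=1\}$, nonpositive on the lower contact set, and zero
elsewhere. Put $O=O(w)=\{v=0\}$. The derivatives of $h$ vanish a.e.\ on its level sets, so
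\begin{equation}\label{EL}
-\lambda\Delta h=w1_O,\qquad\text{and on }O^c:\quad \nabla h=0,\quad wh=|w|>0 .
\end{equation}
For $S_\lambda$ this gives $\lambda\|\nabla h\|_2^2=\int_Owh$ and
$S_\lambda(w)=\int_{O^c}|w|+\frac12\int_Owh$. Hence
\begin{equation}\label{L1}
\lambda\|\nabla h\|_2^2\le\|w\|_1,\qquad
0\le S_\lambda(w)\le\|w\|_1\le S_\lambda(w)+\frac32\int_O|w| .
\end{equation}

\begin{lemma}\label{hess}
For $\zeta\in L^2$ of mean zero, put $\mathcal R(w,\zeta)=S(w+\zeta)-S(w)-\la\zeta,h\ra$, and let
$h'$ be a maximizer for $w+\zeta$. Then
\[
0\le\mathcal R(w,\zeta)\le\frac{\|\zeta\|_{-1}^2}{2\lambda},\qquad
\|\nabla h'-\nabla h\|_2\le\frac{\|\zeta\|_{-1}}\lambda .
\]
Moreover, for $f\in H^1$,
\begin{equation}\label{second}
\sum_{i=1}^d\limsup_{t\downarrow0}t^{-2}\mathcal R(w,t\partial_if)\le\frac1{2\lambda}\int_Of^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $h$ is admissible for $w+\zeta$, we have $\mathcal R\ge0$. Put $k=h'-h$. The sign conditions on
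$v$ give $vk=-|v||k|$, and expanding the square yields
\[
\mathcal R(w,\zeta)=\la\zeta,k\ra-\frac\lambda2\|\nabla k\|_2^2-\int|v||k| .
\]
This proves the upper bound. Adding the variational inequalities for $h$ and $h'$ gives
$\lambda\|\nabla k\|_2^2\le\la\zeta,k\ra$, which is the Lipschitz bound.

Now take $\zeta=t\partial_if$ and write $k=tk_t$. Since $\mathcal R\ge0$, we have
$\|\nabla k_t\|_2=O(1)$ and $\int|v||k_t|=O(t)$. If $|O^c|>0$, then $k_t$ is bounded in $H^1$ and
each weak limit point vanishes a.e.\ on $O^c$, as does its gradient. So in all cases, every weak limit
point $\nabla k_0$ of $\nabla k_t$ vanishes a.e.\ on $O^c$. Along the corresponding sequence,
\[
\limsup t^{-2}\mathcal R(w,t\partial_if)\le-\la f1_O,\partial_ik_0\ra-\frac\lambda2\|\nabla k_0\|_2^2
\le\frac1{2\lambda}\|\partial_i(f1_O)\|_{-1}^2 .
\]
Sum over $i$ and use \eqref{planch}.
\end{proof}

We apply $S$ to adapted processes that satisfy, in the sense of distributions,
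\begin{equation}\label{w}
dw=(\Delta p-\nabla\cdot j)\,dt-\sum_k\nabla\cdot(f_k\,dB^k).
\end{equation}
Write $|f|^2=\sum_kf_k^2$. We call $w$ \emph{admissible} if $w_0\in L^2$ is deterministic,
$\|w_t\|_1$ is bounded by a constant, $j$ and $|f|$ are in $L^2(\Omega\times Q)$, and
$w\in L^\nu(\Omega\times Q)$, $p\in L^{\nu'}(\Omega\times Q)$ for some $\nu\in[2,\infty]$.

\begin{lemma}\label{ito}
If $w$ is admissible, then for a.e.\ $t$,
\[
\EE S(w_t)+\frac1\lambda\,\EE\int_0^t\!\int_{O(w_s)}\Big(pw-\frac12|f|^2\Big)
\le S(w_0)+\EE\int_0^t\la j_s,\nabla h_s\ra\,ds .
\]
\end{lemma}

\begin{proof}
Let $\Pi_\ell$ be convolution with the $\ell$-th Fej\'er kernel, and let $V_\ell$ be the
finite-dimensional space of mean-zero functions in its range. Take an independent $V_\ell$-valued
random variable $\xi_\ell$ with a smooth density and $\|\xi_\ell\|_\infty\le1/\ell$. Put
$w^\ell=\Pi_\ell w+\xi_\ell$, with associated $h^\ell$ and $O^\ell$.

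By Lemma \ref{hess}, $S$ is $C^{1,1}$ on the affine space $\int w_0+V_\ell$. The function
$y\mapsto\EE S(y+\xi_\ell)$ is smooth there, and its Hessian is the average of the a.e.\ defined
Hessian of $S$. Apply It\^o's formula to this function and $\Pi_\ell w$. The stochastic integral is a
martingale because $\Pi_\ell w$ is bounded. By \eqref{EL} and \eqref{second},
\[
\EE S(w^\ell_t)+\frac1\lambda\,\EE\int_0^t\!\int_{O^\ell}
\Big(w^\ell\,\Pi_\ell p-\frac12\sum_k(\Pi_\ell f_k)^2\Big)
\le\EE S(w^\ell_0)+\EE\int_0^t\la\Pi_\ell j,\nabla h^\ell\ra .
\]
As $\ell\to\infty$, we have $w^\ell\Pi_\ell p\to wp$ and $\sum_k(\Pi_\ell f_k)^2\to|f|^2$ in
$L^1(\Omega\times Q)$, and $\nabla h^\ell\to\nabla h$ in $L^2(\Omega\times Q)$. Along a subsequence,
$1_{O^\ell}\to\vartheta$ weakly-$*$, with $0\le\vartheta\le1$. Passing to the limit in \eqref{EL}
gives $\vartheta w=1_Ow$. As $\{w=0\}\subset O$, it follows that $\vartheta\le1_O$. Thus
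$\vartheta(pw-\frac12|f|^2)\ge1_O(pw-\frac12|f|^2)$. Fatou's lemma handles the first term, since
$S(w_t^\ell)\ge\int w_0$.
\end{proof}

\subsection{A multi-scale stability estimate}

\begin{lemma}\label{stab}
Let $w$ be admissible, with $w_0=0$ and $\|w_t\|_1\le c_1$. Suppose that there are nonnegative random
fields $P,b,\varsigma,g,j_0$ such that
\[
pw-\tfrac12|f|^2\ge P-b,\qquad |w|^q+\varsigma^{2q'}\le c_1P,\qquad |j|\le\varsigma g+j_0 .
\]
Then for every integer $M\ge1$,
\[
\EE\|w\|_{L^1(Q)}\le C(X+X^{1/q}),\qquad
X=\frac1M\,\EE\|g\|_{L^2(Q)}^2+2^M\,\EE\big(\|b\|_{L^1(Q)}+\|j_0\|_{L^2(Q)}\big),
\]
where $C$ depends only on $c_1,q,d,T$.
\end{lemma}

\begin{proof}
We may assume $X<\infty$, so that $P$ is integrable. For $1\le i\le M$ let $\lambda_i=2^{-i}$, let
$h_i,O_i$ correspond to $S_{\lambda_i}(w_t)$, and put $D_i=\lambda_i^{-1}\int_{O_i}P$. The
Gagliardo--Nirenberg and Calder\'on--Zygmund inequalities and \eqref{EL} give
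\[
\|\nabla h_i\|_{2q}^2\le C\|h_i\|_\infty\|\Delta h_i\|_q\le C\lambda_i^{-1}\|w1_{O_i}\|_q
\le C\lambda_i^{-1/q'}D_i^{1/q}.
\]
Also $\|\varsigma^21_{O_l}\|_{q'}\le C(\lambda_lD_l)^{1/q'}$, and $\nabla h_l$ vanishes outside $O_l$.
For $i\le l$, H\"older's inequality therefore yields
\[
\int\varsigma^2|\nabla h_i||\nabla h_l|
\le C\Big(\frac{\lambda_l}{\lambda_i}\Big)^{\frac1{2q'}}D_i^{\frac1{2q}}D_l^{1-\frac1{2q}}
\le C\,2^{-\frac{l-i}{2q'}}(D_i+D_l).
\]
Summing, we get $\int\varsigma^2(\sum_i|\nabla h_i|)^2\le C\sum_iD_i$, with $C$ independent of $M$.
Together with \eqref{L1}, this implies
\[
\sum_i\la j,\nabla h_i\ra\le\frac12\sum_iD_i+C\|g\|_2^2+C2^{M/2}\|j_0\|_2 .
\]
Now sum the inequalities of Lemma \ref{ito} and divide by $M$. For a.e.\ $t$,
\[
\frac1M\sum_{i=1}^M\Big(\EE S_{\lambda_i}(w_t)+\frac12\,\EE\int_0^tD_i\,ds\Big)\le CX .
\]
By \eqref{L1}, $\|w_t\|_1\le S_{\lambda_i}(w_t)+CD_i^{1/q}$ for every $i$. Average over $i$, integrate
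in $t$, and use Jensen's inequality.
\end{proof}

\subsection{Uniform integrability of the It\^o correction}

\begin{lemma}\label{log}
Fix an initial datum with values in a compact subset of the interior of $J$, and let $\rho$ solve
\eqref{ctrl}. Consider either of the following situations:
\begin{itemize}
\item[(1)] type \textup{(E)}, $g\in\cA_N$, $\kappa\ge\kappa_0>0$ and $t=T$;
\item[(2)] type \textup{(E)} or type \textup{(Z)} with $m=1$, $g=0$, and arbitrary $\kappa,t>0$.
\end{itemize}
There is a function $\omega$ with $\omega(0+)=0$, independent of $\e,g,t$, such that for small
$\gamma$ and all $n\ge n_0(\gamma)$,
\[
\frac1t\,\EE\int_0^t\|\psi_n(\rho_s)-\psi^\gamma(\rho_s)\|_1\,ds\le\omega(\gamma).
\]
\end{lemma}

\begin{proof}
Write $\bar\EE=t^{-1}\EE\int_0^t\!\int_\TT$, and let $\bar\PP$ be the associated probability. Let
$\rho_0\ge\gamma_0>0$ and $\gamma\le\gamma_0/4$. We apply Lemma \ref{ito} to $S^+$, with
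\[
w=\rho-2\gamma,\quad p=\Psi_\e(\rho)-\Psi_\e(2\gamma),\quad j=\sigma_n(\rho)\,\eta_\e*g,\quad
|f|^2=\kappa\sigma_n(\rho)^2\le C\kappa\rho .
\]
Since $w_0\ge0$, we have $S^+(w_0)=\int w_0=\int w_s\le S^+(w_s)$.

By \eqref{EL}, $\{\rho\le2\gamma\}\subset O$ and $\int_O\rho=2\gamma|O|$. Markov's inequality on $O$
gives $|O|\le2|\{\rho\le4\gamma\}|$. Moreover,
\[
\int_Opw\ge\frac{\kappa\gamma}2\int(\psi_n(\gamma)-\psi_n(\rho))^+,\qquad
\int_O|f|^2\le C\kappa\gamma|O| .
\]
In situation (1) we must also bound $\nabla h$. As $w\le1$, we have
$|O^c|\ge\int_{O^c}w=\int w\ge\gamma_0/2$. Since $h=1$ on $O^c$, Poincar\'e's inequality gives
$\|1-h\|_2\le C\|\nabla h\|_2$. Therefore
\[
\|\nabla h\|_2^2=\int_O(2\gamma-\rho)(1-h)\le C\gamma|O|^{1/2}\|\nabla h\|_2,
\]
so that $\la j,\nabla h\ra\le C\gamma\|g\|_2|O|^{1/2}$. Insert these bounds in Lemma \ref{ito} and
divide by $\kappa\gamma t$. In both situations,
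\begin{equation}\label{dg}
\bar\EE(\psi_n(\gamma)-\psi_n(\rho))^+\le C\,\bar\PP(\rho\le4\gamma)^{1/2}.
\end{equation}

One fixed value of $\gamma$ gives $\bar\EE\,\psi_n(\rho)^-\le C$. Hence
$\bar\PP(\rho\le4\gamma)\le C/|\psi(4\gamma)|$ for small $\gamma$ and $n\ge n_0(\gamma)$. If
$\psi(0+)=-\infty$, the left side of \eqref{dg} is thus uniformly small as $\gamma\to0$. If $\psi(0+)$
is finite, it is at most $\psi(\gamma)-\psi(0+)$, which also tends to $0$.

It remains to treat the upper truncation. For type (E), apply the same argument to $1-\rho$. For
$m=1$, use $(\psi_n(\rho)-\psi_n(1/\gamma))^+\le\frac14\log^+(\gamma\rho)\le\gamma\rho$ and
conservation of mass.
\end{proof}

\section{The frozen equation and the skeleton equations}

\subsection{The frozen equation}
In this subsection (A4) holds. An \emph{observable} is a map of the form $G(u)=F(u)$ or
$G(u)=(\eta_\e*F(u))^2$, with $F\in C([0,1])$. We call it Lipschitz if $F$ is. In that case
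\begin{equation}\label{lip}
|G(u)-G(u')|\le C\big(|u-u'|+\eta_\e*|u-u'|\big).
\end{equation}

\begin{proposition}\label{frozen}
Let $\theta\in(0,1)$. Then $\EE\int_0^T\|u_t^{\e,\theta}-\theta\|_{-1}^2dt\to0$. For every observable
$G$ there is a number $\bar G(\theta)$, which depends on $\delta(\e)$ and $n(\e)$ only through $a$,
such that
\[
\int_Q\varphi\,G(u^{\e,\theta})\to\bar G(\theta)\int_Q\varphi\quad\text{in }L^2(\Omega),
\qquad\varphi\in L^2(Q).
\]
\end{proposition}

\begin{proof}
By uniform approximation we may take $G$ Lipschitz. Let $L=1/\delta$ and
$U(t,y)=u^{\e,\theta}(\delta^2t,\delta y)$. On the torus $\TT_L$ of side $L$, with a new cylindrical
Wiener process,
\[
dU=\Delta\Psi_\e(U)\,dt-\sqrt{\e\delta^{-d}}\;\nabla\cdot(\sigma_n(U)\,\eta*dW),\qquad U_0=\theta .
\]
In these variables the kernel in $G$ is $\eta$. The law of $U$ is translation invariant. In Steps 1
and 2, norms refer to $\TT_L$, and constants do not depend on $L$.

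\smallskip
\textbf{Step 1. (A variance bound).}
Let $U^g$ be driven by $W+\int_0^\cdot g$. Let $U'$ be a solution on $[s,\infty)$ of the same mass,
driven by $W$, and put $w=U^g-U'$. Apply It\^o's formula to $\|w\|_{-1}^2$. By \eqref{planch} and
\eqref{CS}, the term containing $\psi_n$ absorbs the quadratic variation. Hence
\begin{equation}\label{Hm}
\EE\|w_t\|_{-1}^2+2c_0\,\EE\int_s^t\|w\|_2^2\le\EE\|w_s\|_{-1}^2+C\,\EE\int_s^t\|g\|_2\|w\|_{-1}.
\end{equation}
If $s=0$ and $U'=U$, the Cauchy--Schwarz inequality shows that the left side is at most
$Ct\,\EE\int_0^t\|g\|_2^2$.

Let $X$ be a bounded functional which, on paths of the given mass, is $\Lambda$-Lipschitz for the norm
$\|w_t\|_{-1}+\|w\|_{L^2((0,t)\times\TT_L)}$. By the representation \eqref{BD}, for $\alpha\in\RR$,
\[
\log\EE e^{\alpha(X(U)-\EE X(U))}
=\sup_g\EE\Big[\alpha\big(X(U^g)-X(U)\big)-\frac12\int_0^t\|g\|_2^2\Big]\le C\alpha^2\Lambda^2t .
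\]
Letting $\alpha\to0$, we obtain
\begin{equation}\label{var}
\operatorname{Var}X(U)\le C\Lambda^2t .
\end{equation}
For $X=\int_Q\varphi\,G(u^{\e,\theta})$ we have $t=TL^2$ and
$\Lambda\le CL^{-(d+2)/2}\|\varphi\|_{L^2(Q)}$. Its variance is thus $O(L^{-d})$, and only its mean
remains to be found.

\smallskip
\textbf{Step 2. (Relaxation, uniformly in $L$).}
Let $e$ be a real normalized eigenfunction of $-\Delta$ on $\TT_L$ with eigenvalue $|k|^2>0$. The
variable $\la U_t,e\ra$ is centred, so \eqref{var} gives $\EE\la U_t,e\ra^2\le Ct|k|^2$. At most
$C(Lk_0)^d$ elements of an eigenbasis have $0<|k|\le k_0$. For the others we use
$\|U_t-\theta\|_2^2\le L^d$. With $k_0=t^{-1/(d+2)}$ and $\beta=2/(d+2)<1$,
\begin{equation}\label{growth}
L^{-d}\,\EE\|U_t-\theta\|_{-1}^2\le Ctk_0^d+k_0^{-2}\le Ct^\beta .
\end{equation}
In the original variables, $\EE\|u_t^{\e,\theta}-\theta\|_{-1}^2\le CL^{2\beta-2}t^\beta$. This proves
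the first assertion.

Put $\phi(t)=\EE\,G(U_t)(y)$, which does not depend on $y$. Use \eqref{Hm} with $g=0$ and $U'$
restarted from $\theta$ at time $s$. By \eqref{lip} and \eqref{growth},
\[
\int_0^\infty|\phi(t+s)-\phi(t)|^2dt\le Cs^\beta .
\]
Let $A_\tau^\e=\tau^{-1}\int_0^\tau\phi$. Integration over $s\in(0,\tau)$ gives the first bound in
\begin{equation}\label{relax}
\frac1\tau\int_0^\tau|\phi-A^\e_\tau|^2\le C\tau^{\beta-1},\qquad
\sup_{\tau'\ge\tau}|A^\e_{\tau'}-A^\e_\tau|\le C\tau^{(\beta-1)/2}.
\end{equation}
The second follows from the first when $\tau'\le2\tau$, and in general by summing over dyadic scales.

\smallskip
\textbf{Step 3. (The limit at a fixed microscopic time).}
We show that $A_\tau^\e$ is Cauchy as $\e\to0$, for fixed $\tau$. Fix $R\ge2$ and a small $\gamma$.
Let $U,U'$ correspond to two parameter sets $(\e,\delta,n)$ and $(\e',\delta',n')$, and extend them
periodically to $\RR^d$. Below, $o(1)$ refers to $\e,\e'\to0$.

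Construct both noises by restricting one white noise on $\RR^d$ to the centred cubes of sides $L$ and
$L'$. For $L,L'>4R+2$, the mollified noises agree on the ball $B_{2R}$. On that ball, $w=U-U'$
satisfies \eqref{w} with $j=0$ and
\[
p=\Psi_\e(U)-\Psi_{\e'}(U'),\qquad f_k=\varsigma e_k,\qquad
\varsigma=\sqrt{\kappa_\e}\,\sigma_n(U)-\sqrt{\kappa_{\e'}}\,\sigma_{n'}(U'),\qquad\sum_ke_k^2=1 .
\]
Let $p^\gamma=(\Phi+\frac a2\psi^\gamma)(U)-(\Phi+\frac a2\psi^\gamma)(U')$, so that
$|p^\gamma|\le C_\gamma$. Lemma \ref{log}(2) with $t=\tau\delta^2$ and translation invariance give
\[
R^{-d}\,\EE\int_0^\tau\!\int_{B_{2R}}|p-p^\gamma|\le C\tau\omega(\gamma)+o(1).
\]
Also $|\varsigma-\sqrt a(\sigma(c_\gamma U)-\sigma(c_\gamma U'))|\le C\sqrt\gamma+o(1)$. By \eqref{CS},
\[
\varsigma^2-2p^\gamma w\le-2c_0w^2+C\sqrt\gamma+o(1).
\]

Choose $\zeta\in C_c^\infty(B_{2R})$ with $1_{B_R}\le\zeta\le1$ and $|\nabla^i\zeta|\le CR^{-i}$ for
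$i=1,2$. On $\RR^d$ set
\[
\|v\|_*^2=\int v\,(R^{-1}-\Delta)^{-1}v,\qquad H=(R^{-1}-\Delta)^{-1}(\zeta w),\qquad
Z=R^{-d}\,\EE\|\zeta w\|_*^2 .
\]
Since $|w|\le1$, we have $|H|\le R$ and $|\nabla H|\le C\sqrt R$. Moreover
$\int H^2\le R\|\zeta w\|_*^2$. The drift contributes $2\int p\,\Delta(\zeta H)$ to
$d\|\zeta w\|_*^2$, and
\[
\Delta(\zeta H)=-\zeta^2w+R^{-1}\zeta H+O(R^{-1/2})1_{B_{2R}}
\]
is uniformly bounded. For the quadratic variation, write
$\zeta\partial_if_k=\partial_i(\zeta f_k)-f_k\partial_i\zeta$, and use
$\sum_i\|\partial_iv\|_*^2\le\int v^2$ and $\|v\|_*^2\le R\int v^2$. This gives
\[
\sum_{k,i}\|\zeta\partial_if_k\|_*^2\le\int\zeta^2\varsigma^2+CR^{d-1/2}.
\]
Finally, $R^{-d-1}\EE\int|p^\gamma\zeta H|\le C_\gamma(Z/R)^{1/2}\le Z+C_\gamma/R$. As $Z(0)=0$,
Gronwall's inequality yields
\[
R^{-d}\,\EE\int_0^\tau\!\int_{B_R}w^2
\le C_\tau\big(C_\gamma R^{-1/2}+\omega(\gamma)+\sqrt\gamma\big)+o(1).
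\]
By \eqref{lip} and translation invariance, $|A_\tau^\e-A_\tau^{\e'}|^2$ is at most $C_\tau$ times the
left side. Let $\e,\e'\to0$, then $R\to\infty$, then $\gamma\to0$. Thus $A^\e_\tau$ has a limit
$A_\tau$, which is the same for all choices of $\delta(\e)$ and $n(\e)$ with $\kappa_\e\to a$.

By \eqref{relax}, $\bar G(\theta)=\lim_{\tau\to\infty}A_\tau$ exists, $A^\e_{TL^2}\to\bar G(\theta)$,
and $\phi(L^2\,\cdot)\to\bar G(\theta)$ in $L^2(0,T)$. This is the convergence of the means.
\end{proof}

\begin{lemma}\label{props}
The functions $\bar G$ extend continuously to $[0,1]$, and $\bar G$ is Lipschitz if $G$ is. The limit
$\bar\psi$ in \eqref{coef} exists on $[0,1]$ with values in $[-\infty,\infty]$, and is finite on
$(0,1)$. For $\theta>\theta'$,
\begin{equation}\label{eff}
\bar\Psi(\theta)-\bar\Psi(\theta')\ge c_0(\theta-\theta'),\qquad
\big|\sqrt{\chi(\theta)}-\sqrt{\chi(\theta')}\big|^2\le C(\theta-\theta').
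\end{equation}
\end{lemma}

\begin{proof}
By (K1), $\|u_t^{\e,\theta}-u_t^{\e,\theta'}\|_1\le\theta-\theta'=\int(u_t^{\e,\theta}-u_t^{\e,\theta'})$.
In particular $u^{\e,\theta}\ge u^{\e,\theta'}$. The $L^1$ bound and \eqref{lip} give the Lipschitz
property, and continuity follows by approximation. The same bound gives the estimate for $\chi$,
since $\|\eta_\e*(\sigma(u)-\sigma(u'))\|_2^2\le C\|u-u'\|_1$.

The map $F\mapsto\bar F$ is linear and positive, and it preserves monotonicity because the solutions
are ordered. By conservation of mass it fixes the identity function, and $\bar F(0)=F(0)$,
$\bar F(1)=F(1)$. As $\gamma\downarrow0$, the functions $\overline{(\psi^\gamma)^\pm}$ increase. Their
limits are finite on $(0,1)$ by Lemma \ref{log}, and at each endpoint one of them is zero. So
$\bar\psi$ is well defined and nondecreasing. Since $\Phi(r)-c_0r$ is nondecreasing, the first
inequality in \eqref{eff} follows.
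\end{proof}

\subsection{The skeleton equations}

\begin{lemma}\label{uniq}
For $g\in L^2(Q)$, equation \eqref{ska} has at most one solution. So does \eqref{sk0} for type
\textup{(E)}.
\end{lemma}

\begin{proof}
The difference $w$ of two solutions is admissible with $\nu=\infty$ and $f=0$. By \eqref{eff},
respectively (A1), Lemma \ref{stab} applies with $P=c_0w^2$, $\varsigma=C|w|^{1/2}$ and $b=j_0=0$.
Let $M\to\infty$.
\end{proof}

Under (A3) we use the auxiliary equation
\begin{equation}\label{aux}
\partial_t\hat\rho=\Delta\Phi_n(\hat\rho)-\nabla\cdot(\sigma_n(\hat\rho)\,\eta_\e*g),\qquad
\hat\rho_0=\rho_0^\e .
\end{equation}
It is non-degenerate, $\sigma_n$ is bounded and Lipschitz, and $\eta_\e*g\in L^2(0,T;L^\infty)$. By
standard parabolic theory it has a unique solution $\hat\rho^{\e,g}\in L^2(0,T;H^1)\cap L^q(Q)$, with
norm bounded in terms of $\e$ and $\|g\|_{L^2(Q)}$. This solution is $J$-valued, conserves mass, and
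is adapted if $g$ is. The next proposition follows the compactness argument of \cite{FG23}.

\begin{proposition}\label{skel}
Assume \textup{(A3)}, and let $g^\e$ be deterministic with $\|g^\e\|^2_{L^2(Q)}\le N$. For type
\textup{(Z)}, $\int_Q(\hat\rho^{\e,g^\e})^{m+2/d}\le C_N$. For both types, if $g^\e\to g$ weakly, then
$\hat\rho^{\e,g^\e}$ converges in $L^1(Q)$ to the solution of \eqref{sk0}.
\end{proposition}

\begin{proof}
Write $z=\hat\rho^{\e,g^\e}$. For type (Z), test \eqref{aux} with $\log(z+\iota)$, use
$\sigma_n\le\sigma$ and Young's inequality, and let $\iota\downarrow0$. This gives
\[
\sup_t\int z_t\log z_t+\int_Q|\nabla z^{m/2}|^2\le C_N .
\]
Conservation of mass and the Gagliardo--Nirenberg inequality give the bound in $L^{m+2/d}(Q)$.

If $m\le2$, then $\nabla z=\frac2mz^{1-m/2}\nabla z^{m/2}$ is bounded in $L^1(Q)$. If $m\ge2$, then
$|z(x)-z(y)|\le|z^{m/2}(x)-z^{m/2}(y)|^{2/m}$. In both cases spatial translations are equicontinuous
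in $L^1(Q)$. Also, $\partial_tz$ is bounded in $L^1(0,T;H^{-s})$ for large $s$. By the
Aubin--Lions--Simon theorem \cite{Si}, the family is relatively compact in $L^1(Q)$, and hence in
$L^m(Q)$. For type (E), testing with $z$ gives a bound in $L^2(0,T;H^1)$ and compactness in $L^2(Q)$.

Along a convergent subsequence, $\Phi_n(z)$ converges in $L^1(Q)$ and $\sigma_n(z)$ converges in
$L^2(Q)$, while $\eta_\e*g^\e\to g$ weakly by (A2). So the limit solves \eqref{sk0}. It is unique by
\cite{FG23} for type (Z) and by Lemma \ref{uniq} for type (E).
\end{proof}

\section{Convergence of the controlled processes}

\subsection{The subcritical regime}

\begin{proposition}\label{sub}
Under \textup{(A3)}, for all small $\e$,
\[
\sup_{g\in\cA_N}\EE\|\rho^{\e,g}-\hat\rho^{\e,g}\|_{L^1(Q)}\le C_N|\log\kappa_\e|^{-1/q}.
\]
\end{proposition}

\begin{proof}
Write $\rho=\rho^{\e,g}$ and $z=\hat\rho^{\e,g}$. The difference $w=\rho-z$ is admissible with $\nu=q$,
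$w_0=0$ and
\[
p=\Phi_n(\rho)-\Phi_n(z)+\frac\kappa2\psi_n(\rho),\qquad
j=(\sigma_n(\rho)-\sigma_n(z))\,\eta_\e*g,\qquad|f|^2=\kappa\sigma_n(\rho)^2 .
\]
Put $P=\frac12(\Phi(\rho)-\Phi(z))w$ and $\varsigma=|\sigma(\rho)-\sigma(z)|$. Let $V=1+z^{m+2/d}$ for
type (Z) and $V=1$ for type (E). By \eqref{struct},
\[
|w|^q+\varsigma^{2q'}\le CP,\qquad\sigma_n(\rho)^2\le2\sigma(z)^2+2\varsigma^2\le C(V+P).
\]

We claim that $\psi_n(\rho)w\ge-CV$. If $\rho\le\frac12$, then
$\psi_n(\rho)w\ge-\rho|\psi(\rho)|\ge-C$. If $\rho>\frac12$ and the type is (E), then
$\psi_n(\rho)w\ge-(1-\rho)\psi(\rho)\ge-C$. If $\rho>\frac12$ and the type is (Z), the product is
negative only when $z>\rho$, and then it is at least $-z\psi(z)\ge-CV$.

Consequently $pw-\frac12|f|^2\ge P-C\kappa V$ once $\kappa$ is small. By Proposition \ref{skel},
$\int_QV\le C_N$. Lemma \ref{stab} therefore applies with $X\le N/M+C_N2^M\kappa$. Take
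$M=\lfloor\frac12\log_2(1/\kappa)\rfloor$.
\end{proof}

\subsection{The critical regime}
In this subsection (A4) holds.

\begin{lemma}\label{tight}
The solutions of \eqref{ctrl} with controls in $\cA_N$ are tight in $C([0,T];H^{-1})$ along any
sequence with $n\to\infty$ and with $\e$ either fixed or tending to $0$.
\end{lemma}

\begin{proof}
The $[0,1]$-valued functions form a compact subset of $H^{-1}$, so it suffices to consider
$\la\rho_t,\varphi\ra$ for smooth $\varphi$. Replace $\psi_n$ by $\psi^\gamma$ in its drift. By Lemma
\ref{log}, for large $n$ this changes the process by at most $C\omega(\gamma)$ in
$L^1(\Omega;C([0,T]))$. The modified process is the sum of a uniformly $\frac12$-H\"older function and
a martingale whose bracket is uniformly Lipschitz. It is therefore tight.
\end{proof}

Let $g^\e\in\cA_N$, and write
\[
\rho^\e=\rho^{\e,g^\e},\qquad w^{\e,\theta}=\rho^\e-u^{\e,\theta},\qquad
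Y^\e=\eta_\e*\sigma(\rho^\e),\qquad Y^{\e,\theta}=\eta_\e*\sigma(u^{\e,\theta}).
\]
Here $u^{\e,\theta}$ is driven by the same $W$ as $\rho^\e$, but carries no control. Let $\theta$ range
over the rationals in $(0,1)$, and let $G$ range over the observables for which $F$ is $\sigma$ or a
polynomial with rational coefficients. The countably many fields
\[
Y^\e g^\e,\quad|w^{\e,\theta}|,\quad G(\rho^\e),\quad G(u^{\e,\theta}),\quad Y^\e Y^{\e,\theta}
\]
lie in balls of $L^2(Q)$, which are compact and metrizable for the weak topology. Together with
$\rho^\e\in C([0,T];H^{-1})$ and $\|g^\e\|_{L^2(Q)}^2$, they converge jointly in law along a
subsequence. By Skorokhod's theorem we may treat this convergence as almost sure. Denote the limit of
$\rho^\e$ by $\rho$, that of the energy by $\mathfrak e$, and weak limits of fields by square brackets.

The next lemma says that the control does not disturb the microscopic statistics.

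\begin{lemma}\label{loc}
Almost surely, $[\,|w^{\e,\theta}|\,]=|\rho-\theta|$ for rational $\theta$, and
$[G(\rho^\e)]=\bar G(\rho)$ for every observable $G$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{ito} to $S_\lambda$ and $w=w^{\e,\theta}$, with $\lambda\le1$. By \eqref{CS},
$pw-\frac12|f|^2\ge c_0w^2$. By \eqref{L1}, $S_\lambda(w_0)\le1$ and
$\la j,\nabla h\ra\le C\lambda^{-1/2}\|g^\e\|_2$. Hence $\EE\int_0^T\!\int_Ow^2\le C_N\lambda^{1/2}$,
and \eqref{L1} gives
\[
\EE\|w^{\e,\theta}\|_{L^1(Q)}\le\EE\int_0^TS_\lambda(w_t^{\e,\theta})\,dt+C_N\lambda^{1/4}.
\]
By Proposition \ref{frozen}, $w^{\e,\theta}\to\rho-\theta$ in law in $L^2(0,T;H^{-1})$. By Lemma
\ref{hess}, $S_\lambda$ is $H^{-1}$-continuous on functions of a given mean. Let $\e\to0$, use
$S_\lambda\le\|\cdot\|_1$, and let $\lambda\to0$. We find
\[
\EE\int_Q[\,|w^{\e,\theta}|\,]\le\EE\int_Q|\rho-\theta| .
\]
Since $[\,|w^{\e,\theta}|\,]\ge|\rho-\theta|$ by convexity, equality holds a.e.

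For Lipschitz $G$ in our countable family, \eqref{lip} and Proposition \ref{frozen} now give
$|[G(\rho^\e)]-\bar G(\theta)|\le C|\rho-\theta|$ a.e., simultaneously for all rational $\theta$. Let
$\theta\to\rho(t,x)$. General observables follow by uniform approximation.
\end{proof}

\begin{proposition}\label{upper}
Almost surely, $\bar\Psi(\rho)\in L^1(Q)$ and
\begin{equation}\label{lim}
\partial_t\rho=\Delta\bar\Psi(\rho)-\nabla\cdot[Y^\e g^\e],\qquad\rho|_{t=0}=\rho_0 .
\end{equation}
Moreover $2I_a(\rho)\le\mathfrak e$. Thus condition \textup{(a)} of Theorem \ref{crit} holds.
\end{proposition}

\begin{proof}
By Lemmas \ref{log} and \ref{loc}, $\EE\int_Q\overline{(\psi^\gamma)^\pm}(\rho)$ is bounded uniformly
in $\gamma$. By monotone convergence, $\overline{\psi^\gamma}(\rho)\to\bar\psi(\rho)$ in
$L^1(\Omega\times Q)$.

Test \eqref{ctrl} with $\varphi\in C_c^\infty([0,T)\times\TT)$. The stochastic integral has variance
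$O(\e)$. As $\eta_\e$ is even and $\sigma_n\to\sigma$ uniformly, the control term equals
\[
\int_Qg^\e\cdot\eta_\e*(\sigma_n(\rho^\e)\nabla\varphi)=\int_QY^\e g^\e\cdot\nabla\varphi+o(1).
\]
In the diffusion term, replace $\psi_n$ by $\psi^\gamma$, with a mean error of at most
$C\omega(\gamma)$. Let $\e\to0$ using Lemma \ref{loc}, and then let $\gamma\to0$. This proves
\eqref{lim}.

For any bounded vector field $\zeta$, we have $2Y^\e g^\e\cdot\zeta-(Y^\e)^2|\zeta|^2\le|g^\e|^2$.
Lemma \ref{loc} gives $[(Y^\e)^2]=\chi(\rho)$, so
\[
\int_Q\big(2[Y^\e g^\e]\cdot\zeta-\chi(\rho)|\zeta|^2\big)\le\mathfrak e .
\]
Taking the supremum over $\zeta$ shows that $[Y^\e g^\e]=\sqrt{\chi(\rho)}\,g$ for some $g$ with
$\|g\|^2_{L^2(Q)}\le\mathfrak e$.
\end{proof}

To attain equality in the last estimate, the control must oscillate together with $Y^\e$. We build such
controls from the frozen processes.

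\begin{proposition}\label{lower}
If $2I_a(z)<N<\infty$, there are $g^\e\in\cA_N$ such that $\rho^{\e,g^\e}\to z$ in probability in
$C([0,T];H^{-1})$.
\end{proposition}

\begin{proof}
Let $z$ solve \eqref{ska} with $\|g\|^2_{L^2(Q)}<N$. For $k\ge1$ put $g_k=g1_{\{|g|\le k\}}$. Choose a
measurable $\theta_k:Q\to(0,1)$ with finitely many values, all rational, such that
$|\theta_k-z|\le1/k$. Define the bounded predictable control
\[
g^{\e,k}=g_k\sum_{\theta:\ \chi(\theta)>0}1_{\{\theta_k=\theta\}}\frac{Y^{\e,\theta}}{\sqrt{\chi(\theta)}} .
\]
By Proposition \ref{frozen}, its energy converges in probability to a number not exceeding
$\|g\|_{L^2(Q)}^2$.

Fix $k$, and consider a limit point as above for these controls. By Jensen's inequality,
$(Y^\e-Y^{\e,\theta})^2\le C\eta_\e*|w^{\e,\theta}|$. Also $[(Y^{\e,\theta})^2]=\chi(\theta)$. Lemma
\ref{loc} and the Cauchy--Schwarz inequality for weak limits give
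\[
\big|[Y^\e Y^{\e,\theta}]-\chi(\theta)\big|\le C|\rho-\theta|^{1/2}\sqrt{\chi(\theta)} .
\]
Hence $|[Y^\e g^{\e,k}]-\sqrt{\chi(\theta_k)}\,g_k|\le C|g||\rho-\theta_k|^{1/2}$, which is trivially
true where $\chi(\theta_k)=0$. By \eqref{eff},
\[
\big|[Y^\e g^{\e,k}]-\sqrt{\chi(z)}\,g\big|\le C|\rho-z|^{1/2}|g|+j_0,\qquad
j_0=C\big(k^{-1/2}|g|+|g-g_k|\big).
\]
Subtract \eqref{ska} from \eqref{lim} and apply Lemma \ref{stab} pathwise to $w=\rho-z$, with
$P=c_0w^2$, $\varsigma=C|w|^{1/2}$ and $b=0$. Since $\|j_0\|_{L^2(Q)}\to0$ as $k\to\infty$, letting $M$
grow slowly with $k$ gives deterministic numbers $\iota_k\to0$ such that $\|\rho-z\|_{L^1(Q)}\le\iota_k$
a.s., for every limit point.

Since $|\rho-z|\le1$, this also controls the distance in $L^2(0,T;H^{-1})$. We can therefore let
$k=k(\e)\to\infty$ so slowly that the controlled process tends to $z$ in probability in
$L^2(0,T;H^{-1})$, and $\PP(\|g^{\e,k(\e)}\|_{L^2(Q)}^2\ge N)\to0$. Let $g^\e$ be $g^{\e,k(\e)}$,
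switched off when its energy reaches $N$. This does not affect the convergence, and Lemma \ref{tight}
upgrades it to $C([0,T];H^{-1})$.
\end{proof}

\subsection{Sharpness of the scaling}\label{sharp}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $z_t=e^{t\Delta}\rho_0$. It takes values in a compact subset of the interior of $J$, and it is not
constant in space.

(i) Sufficiency is Theorem \ref{main1}. Conversely, $z$ is the only zero of $I_0$, so the LDP implies
$\rho^\e\to z$ in probability in $L^1(Q)$. Suppose that $\kappa_\e\ge\kappa_0>0$ along a sequence. Test
\eqref{ctrl}, with $g=0$, against $\varphi\in C_c^\infty(Q)$. The stochastic integral has variance
$O(\e)$, by (A2) and conservation of mass. Since $z$ solves the heat equation, we get
$\kappa_\e\int_Q\psi_n(\rho^\e)\Delta\varphi\to0$ in probability. On the other hand, Lemma
\ref{log}(2) shows that $\psi_n(\rho^\e)\to\psi(z)$ in $L^1(\Omega\times Q)$. Hence $\Delta\psi(z)=0$.
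As $\psi$ is strictly increasing, $z$ is constant in space, a contradiction.

(ii) Here $\bar\Psi(\theta)=\theta+\frac a2\bar\psi(\theta)$. If $z$ were the limit, then
$\Delta\bar\psi(z)=0$. It is thus enough to show that $\bar\psi$ is strictly increasing on $(0,1)$. Let
$\theta>\theta'$ and $0<4\iota<\theta-\theta'$. Let $F$ be Lipschitz, with $F'=0$ on the
$\iota$-neighbourhood of $\{0,\frac12,1\}$ and $F'=1$ elsewhere. Then $r-F(r)$ has oscillation $4\iota$
on $[0,1]$, so $\bar F(\theta)-\bar F(\theta')\ge\theta-\theta'-4\iota>0$. There is $c>0$ such that
$\psi^\gamma-cF$ is nondecreasing for all $\gamma\le\iota$. Therefore
$\bar\psi(\theta)-\bar\psi(\theta')\ge c(\bar F(\theta)-\bar F(\theta'))>0$.
\end{proof}

\section{Appendix}

\subsection{The variational representation}
Budhiraja and Dupuis \cite{BD} proved that, for a bounded measurable functional $X$ of a cylindrical
Wiener process on a time interval $[0,t]$,
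\begin{equation}\label{BD}
-\log\EE e^{-X(W)}=\inf_g\EE\Big[\frac12\int_0^t\|g_s\|_2^2\,ds+X\Big(W+\int_0^\cdot g_s\,ds\Big)\Big].
\end{equation}
The infimum may be taken over the predictable controls whose energy is bounded by some deterministic
constant.

\subsection{A weak convergence criterion}
At the critical scale, the limit of the controlled process is not determined by the weak limit of the
control. We therefore use the following routine variant of the criterion in \cite{BD}.

\begin{theorem}\label{crit}
Let $\Gamma^\e$ be measurable maps into a Polish space $\mathcal E$, let
$I:\mathcal E\to[0,\infty]$, and put $\rho^{\e,g}=\Gamma^\e(W+\e^{-1/2}\int_0^\cdot g)$. Assume:
\begin{itemize}
\item[(a)] for every $N$, every sequence $\e\to0$ and all $g^\e\in\cA_N$, the pairs
$(\rho^{\e,g^\e},\|g^\e\|^2_{L^2(Q)})$ are tight, and every limit point $(\rho,\mathfrak e)$ satisfies
$2I(\rho)\le\mathfrak e$ a.s.;
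\item[(b)] if $2I(z)<N<\infty$, then $\rho^{\e,g^\e}\to z$ in probability for some $g^\e\in\cA_N$.
\end{itemize}
Then $I$ has compact level sets, and $\{\Gamma^\e(W)\}$ satisfies the LDP with rate function $I$.
\end{theorem}

\begin{proof}
Let $I(z_i)\le c$ for all $i$. By (b), choose $\e_i\to0$ and $g^i\in\cA_{2c+1/i}$ such that the
distance from $\rho^{\e_i,g^i}$ to $z_i$ tends to $0$ in probability. By (a), a subsequence of $z_i$
converges, and its limit $z$ satisfies $I(z)\le c$. So the level sets are compact.

Let $X$ be bounded and continuous on $\mathcal E$. By \eqref{BD},
\[
-\e\log\EE e^{-X(\Gamma^\e(W))/\e}=\inf_g\EE\Big[\tfrac12\|g\|_{L^2(Q)}^2+X(\rho^{\e,g})\Big].
\]
By (b), the upper limit is at most $\inf(I+X)$. Nearly optimal controls have uniformly bounded mean
energy, so switching them off at energy $N$ increases their cost by at most $C/N$. By (a), the lower
limit is then at least $\inf(I+X)-C/N$. Letting $N\to\infty$ gives the Laplace principle, which is
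equivalent to the LDP.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKL} O. Benois, C. Kipnis, C. Landim, Large deviations from the hydrodynamical limit of mean
zero asymmetric zero range processes, \emph{Stochastic Process. Appl.} 55 (1995).

\bibitem{MFT} L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio, C. Landim, Macroscopic fluctuation
theory, \emph{Rev. Mod. Phys.} 87 (2015).

\bibitem{Br} H. Brezis, Monotonicity methods in Hilbert spaces and some applications to nonlinear partial
differential equations, in \emph{Contributions to Nonlinear Functional Analysis}, Academic Press, 1971.

\bibitem{BD} A. Budhiraja, P. Dupuis, A variational representation for positive functionals of infinite
dimensional Brownian motion, \emph{Probab. Math. Statist.} 20 (2000).

\bibitem{CF} F. Cornalba, J. Fischer, The Dean--Kawasaki equation and the structure of density
fluctuations in systems of diffusing particles, arXiv:2109.06500.

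\bibitem{De} D. S. Dean, Langevin equation for the density of a system of interacting Langevin processes,
\emph{J. Phys. A} 29 (1996).

\bibitem{DFG} N. Dirr, B. Fehrman, B. Gess, Conservative stochastic PDE and fluctuations of the symmetric
simple exclusion process, arXiv:2012.02126.

\bibitem{DKP} A. Djurdjevac, H. Kremp, N. Perkowski, Weak error analysis for a nonlinear SPDE
approximation of the Dean--Kawasaki equation, arXiv:2212.11714.

\bibitem{Fe} B. Fehrman, Stochastic PDEs with correlated, non-stationary Stratonovich noise of
Dean--Kawasaki type, arXiv:2504.18370.

\bibitem{FG23} B. Fehrman, B. Gess, Non-equilibrium large deviations and parabolic-hyperbolic PDE with
irregular drift, \emph{Invent. Math.} 234 (2023); arXiv:1910.11860.

\bibitem{FG24} B. Fehrman, B. Gess, Well-posedness of the Dean--Kawasaki and the nonlinear
Dawson--Watanabe equation with correlated noise, \emph{Arch. Ration. Mech. Anal.} 248 (2024);
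arXiv:2108.08858.

\bibitem{FGR} B. Fehrman, B. Gess, Conservative stochastic PDEs on the whole space, arXiv:2410.00254.

\bibitem{GLP} G. Giacomin, J. L. Lebowitz, E. Presutti, Deterministic and stochastic hydrodynamic
equations arising from simple microscopic model systems, in \emph{Stochastic Partial Differential
Equations: Six Perspectives}, Amer. Math. Soc., 1999.

\bibitem{GO} A. Gloria, F. Otto, An optimal variance estimate in stochastic homogenization of discrete
elliptic equations, \emph{Ann. Probab.} 39 (2011).

\bibitem{HW} M. Hairer, H. Weber, Large deviations for white-noise driven, nonlinear stochastic PDEs in
two and three dimensions, \emph{Ann. Fac. Sci. Toulouse Math.} 24 (2015).

\bibitem{Ji} X. Ji, Large deviations for the two-dimensional Dean--Kawasaki equation with Coulomb
interactions, arXiv:2609.23730.

\bibitem{JSW} X. Ji, Y. Sun, Z. Wu, Dean--Kawasaki equation with Biot--Savart and Keller--Segel
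interactions: existence and large deviations, arXiv:2605.13479.

\bibitem{Ka} K. Kawasaki, Stochastic model of slow dynamics in supercooled liquids and dense colloidal
suspensions, \emph{Physica A} 208 (1994).

\bibitem{Kh} R. Z. Khasminskii, On the principle of averaging the It\^o's stochastic differential
equations, \emph{Kybernetika} 4 (1968).

\bibitem{KS} D. Kinderlehrer, G. Stampacchia, \emph{An Introduction to Variational Inequalities and Their
Applications}, Academic Press, 1980.

\bibitem{KOV} C. Kipnis, S. Olla, S. R. S. Varadhan, Hydrodynamics and large deviation for simple
exclusion processes, \emph{Comm. Pure Appl. Math.} 42 (1989).

\bibitem{KR} N. V. Krylov, B. L. Rozovskii, Stochastic evolution equations, \emph{J. Soviet Math.} 16
(1981).

\bibitem{Ma} M. Mariani, Large deviations principles for stochastic scalar conservation laws,
\emph{Probab. Theory Related Fields} 147 (2010).

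\bibitem{Re} F. Rezakhanlou, Hydrodynamic limit for attractive particle systems on $\mathbb Z^d$,
\emph{Comm. Math. Phys.} 140 (1991).

\bibitem{Si} J. Simon, Compact sets in the space $L^p(0,T;B)$, \emph{Ann. Mat. Pura Appl.} 146 (1987).

\bibitem{SWXY} X. Sun, R. Wang, L. Xu, X. Yang, Large deviation for two-time-scale stochastic Burgers
equation, \emph{Stoch. Dyn.} 21 (2021), 2150023.

\end{thebibliography}

\end{document}
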